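# Complex Structures on Polyhedral Kähler Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the complex structure of a polyhedral Kähler manifold extends across the singular set of the metric, producing a normal complex space. There is no restriction on the dimension or on the cone angles. We also show that this complex space is nonsingular when the cone angles are at most $2\pi$.

## 1. Introduction

Let $M$ be a connected, locally finite simplicial complex of pure dimension $2n$, glued isometrically from Euclidean simplices and given its length metric. We assume that each $(2n-1)$-simplex lies in exactly two $2n$-simplices, and that each simplex of lower dimension has connected link. This holds when $M$ is a PL manifold, that is, when all links are PL spheres.

Let $M^\circ$ be the set of points near which $M$ is isometric to an open subset of $\mathbb R^{2n}$. Its complement $\Sigma$ is a subcomplex of dimension at most $2n-2$. A $(2n-2)$-simplex lies in $\Sigma$ exactly when the cone angle around it differs from $2\pi$. One calls $M$ *polyhedral Kähler* if $M^\circ$ carries an orthogonal almost complex structure $J$ such that
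$$
\nabla J=0,\qquad J(T\sigma)=T\sigma\ \text{ for each }(2n-2)\text{-simplex }\sigma\subset\Sigma. \tag{1.1}
$$
The second condition makes sense because $J$ is constant on each $2n$-simplex. It is automatic when the angle is not a multiple of $2\pi$, since $T\sigma$ is then the fixed space of a unitary holonomy map.

Thus $M^\circ$ is a complex manifold, and the problem is whether its complex structure extends over $\Sigma$. If the extension is to be normal, with $\Sigma$ analytic, its structure sheaf can only be
$$
\mathcal O(U)=\{f\in C(U): f\text{ is holomorphic on }U\cap M^\circ\}. \tag{1.2}
$$

Polyhedral Kähler manifolds were introduced by Panov [Pan], who proved that for $n=2$ they are smooth complex surfaces. To our knowledge the problem has remained open for $n\ge3$. In [CHL] and [BP] the complex structure is given in advance. Complex structures on metric cones are constructed in [DS] and [LS], but those cones arise from limits of smooth Kähler manifolds with Ricci curvature bounded below. No such approximation is given here, and an angle greater than $2\pi$ rules one out. We will prove the following two results.

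**Theorem 1.1.** *If $M$ is polyhedral Kähler, then $(M,\mathcal O)$ is a normal complex space of dimension $n$, and $\Sigma$ is an analytic subset. Each tangent cone of $M$ is biholomorphic to an affine variety defined by weighted homogeneous polynomials.*

**Theorem 1.2.** *If in addition $M$ is a PL manifold and all cone angles are at most $2\pi$, then $(M,\mathcal O)$ is a complex manifold, and each tangent cone of $M$ is biholomorphic to $\mathbb C^n$.*

The angle condition says that $M$ has nonnegative curvature in the sense of Alexandrov. We first dispose of the simplest singular points.

**Lemma 1.3.** *Near an interior point of a $(2n-2)$-simplex of $\Sigma$ with angle $2\pi\beta$, the space $(M,\mathcal O)$ is a complex manifold. It has coordinates $(w,z)\in\mathbb C^{n-1}\times\mathbb C$ in which the metric is*
$$
|dw|^2+\beta^2|z|^{2\beta-2}|dz|^2. \tag{1.3}
$$

*Proof.* Locally $M$ is the product of $\mathbb R^{2n-2}$ and a plane cone, with polar coordinates $\rho$ and $\theta\in\mathbb R/2\pi\beta\mathbb Z$. By (1.1), $J$ preserves both factors. Orient the cone by $J$ and put $z=\rho^{1/\beta}e^{i\theta/\beta}$. Then $(w,z)$ is a homeomorphism onto an open set, biholomorphic where $z\neq0$. Riemann's extension theorem identifies (1.2) with the usual sheaf. ∎

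*Remark 1.1.* Singularities do occur in Theorem 1.1, even for PL manifolds. The variety $z_0^3+z_1^2+z_2^2+z_3^2=0$ maps onto a hyperplane of $\mathbb C^4$ by $(z_0^3,z_1^2,z_2^2,z_3^2)$, with branching along four complex planes. The pulled-back metric is polyhedral Kähler, with angles $4\pi$ and $6\pi$. The link of the singular point is $S^5$ [Br], so this is a PL manifold, by the uniqueness of semialgebraic triangulations [SY]. The quotient $\mathbb C^2/\{\pm1\}$ shows that the PL manifold hypothesis in Theorem 1.2 cannot be omitted either.

*Remark 1.2.* The assertions about $(M,\mathcal O)$ are local and involve only the topology and $J$. They therefore persist if, on a ball in a tangent cone, the Kähler potential $r^2$ is replaced by $\pm\log(1\pm r^2)$. This is the local form of the complex elliptic and complex hyperbolic cone manifolds of [Th] and [Mc].

*Remark 1.3.* Several of our tools come from earlier work. The Euler field of a cone is used in [Pan]. Lemma 2.2 is close to the result of [Mc] that the strata of a unitary cone manifold are complex. Replacing a Reeb field by a periodic one, as in §3, is a standard device of Sasakian geometry. The argument of §6 is an adaptation of Mori's [Mo]. Orbifold versions of Mori's method are developed in [LZ]; we prove directly the version we need. The use of Lelong numbers in Lemma 5.3 is in the spirit of [Dem].

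The paper is organized as follows. In §2 we split a tangent cone as $\mathbb C^k\times N$, in such a way that we can argue by descending induction on $k$. In §3 we construct an action of $\mathbb C^*$ on $N$ minus its vertex. In §4 we show that the quotient is projective, and use this to fill in the vertex and prove Theorem 1.1. In §5 we convert the angle condition into positivity of the tangent bundle. This reduces Theorem 1.2 to an algebraic statement, which is proved in §6.

## 2. Preliminaries

Given $x\in M$, subdivide so that $x$ is a vertex, and extend the simplices containing $x$ to infinite cones, which we call cells. Their union is the tangent cone $C=T_xM$. It is again polyhedral Kähler, and we keep the notation $\Sigma$ for its singular set. A ball about its vertex $o$ is identified with a ball about $x$, so it suffices to prove both theorems for $C$.

By the hypothesis on links, any two top cells containing a given point are joined by a chain of such cells in which neighbors share a facet. Hence a broken line can be pushed off the $(2n-2)$-skeleton with an arbitrarily small change in length. In particular $C^\circ$ is connected, and its Riemannian distance is the restriction of the distance on $C$.

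Let $r$ be the distance to $o$, and let $E$ be the vector field on $C^\circ$ that generates the dilations. Since $\nabla E=I$, there is a holomorphic local isometry $D$ from the universal cover of $C^\circ$ to $\mathbb C^n$ which carries $E$ to the position vector field. Thus $r=|D|$.

Let $V$ be the space of parallel vector fields on $C^\circ$ that are tangent to every $(2n-2)$-cell of $\Sigma$. Equivalently, they annihilate the distance to $\Sigma$ near generic points of these cells, so $V$ depends only on the metric. By (1.1), $V$ is a complex vector space. We set
$$
k(x)=\dim_{\mathbb C}V,\qquad S_j=\{x: k(x)\le j\}, \tag{2.1}
$$
and use the same notation on $C$ itself. For $y\in C$, a subscript $y$ will mark objects belonging to the cone $T_yC$, regarded as defined near $y$.

**Lemma 2.1.** *Let $\xi\in V$ or $\xi=JE$. Then $\xi$ is complete on $C^\circ$, and its flow extends to a continuous one-parameter group of isometries of $C$.*

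*Proof.* Under $D$, the field $\xi$ corresponds to the generator of a flow $\phi_t$ on $\mathbb C^n$, which is a translation or multiplication by $e^{it}$. Each of the countably many lifts of an open top cell is mapped by $D$ onto the interior of a polyhedral cone with vertex $0$. Let $Q$ be the union of the linear spans of those faces of these cones that correspond to cells of $\Sigma$. The spans of dimension $2n-2$ are invariant under $\phi_t$, and the others have dimension at most $2n-3$. Therefore
$$
Q'=\bigcup_{t\in\mathbb R}\phi_t(Q)\quad\text{has Hausdorff dimension at most }2n-2. \tag{2.2}
$$

Suppose an integral curve of $\xi$ cannot be continued to time $t_0$. It has constant speed, so it converges to some $y\in\Sigma$. Lift it to the universal cover, with initial point $\tilde x$. For $t$ near $t_0$, the vector $D-D_*E_y$ is constant along the lift. Its value is the developed image of $y$, as seen from an adjacent top cell, so it lies in $Q$. Since $|E_y|\to0$, this value equals $\phi_{t_0}(D\tilde x)$. Thus $D\tilde x\in Q'$.

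Let $U_T\subset C^\circ$ be the open set on which the flow $\Phi_t$ of $\xi$ exists for $|t|\le T$. By (2.2), its complement has zero $(2n-1)$-dimensional measure. So $U_T$ is dense, and paths can be pushed into it with an arbitrarily small change in length. As $\Phi_t$ preserves lengths of paths, it extends to a $1$-Lipschitz map of $C$.

The group law holds on the dense set $\bigcap_T U_T$, hence everywhere. So the maps $\Phi_t$ are isometries, and in particular they preserve $C^\circ$. They depend continuously on $t$ because $|\xi|$ is bounded on bounded sets. ∎

Parallel fields commute, so we obtain an action $v\mapsto\tau_v$ of $V$ on $C$. Define $w:C^\circ\to V$ to be the orthogonal projection of $E$ onto $V$. In the coordinates $D$ it is complex linear, so it is holomorphic and extends to a Lipschitz map on $C$. We have $w(\tau_vy)=w(y)+v$. Put
$$
N=w^{-1}(0),\qquad N^*=N\setminus\{o\},\qquad N^\circ=N\cap C^\circ,\qquad A=\{\tau_vo:v\in V\}.
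$$
We call $A$ the axis. The map
$$
V\times N\longrightarrow C,\qquad (v,y)\mapsto\tau_vy, \tag{2.3}
$$
is a homeomorphism, and restricts to a holomorphic isometry from $V\times N^\circ$ onto $C^\circ$.

If $\dim V=n$, then $|w|=r$, so $N=\{o\}$ and $C=\mathbb C^n$. Consequently $\Sigma=S_{n-1}$.

**Lemma 2.2.** *We have $k(y)=k(o)$ for $y\in A$, and $k(y)>k(o)$ for $y\notin A$. Also, for each $y\in C$ there is $e\in V_y$ such that*
$$
r^2=|e+w_y|^2\quad\text{on }A_y,\text{ near }y. \tag{2.4}
$$

*Proof.* The field $e=E-E_y$ is parallel near $y$ and tangent to each cell containing $y$. So $e\in V_y$, and clearly $V\subset V_y$. Moreover
$$
r^2=|e|^2+2\langle e,w_y\rangle+r_y^2,
$$
and $r_y=|w_y|$ on $A_y$. This gives (2.4).

The function $k$ is invariant under $\tau$, so it remains to consider $y\in N^*$. There the projection of $e$ onto $V$ is $w(y)=0$, whereas $|e|=r(y)>0$. Hence $V_y\neq V$. ∎

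It follows that the sets $S_j$ are closed, and that $S_j$ coincides with $A_y$ near any point $y$ with $k(y)=j$.

## 3. An action of $\mathbb C^*$

We prove the following assertion by descending induction on $k=k(o)$:
$$
(C,\mathcal O)\text{ is a normal complex space, and each }S_j\text{ is analytic.} \tag{3.1}
$$
It holds for $k=n$. Assume now that $m=n-k\ge1$. By Lemma 2.2 and the inductive hypothesis, the conclusion of (3.1) holds on $C\setminus A$.

We will use Riemann's theorem in this form: a continuous map from a normal space to a complex space is holomorphic if it is holomorphic off a nowhere dense analytic set. It shows that $V$ acts holomorphically on $C\setminus A$. Since $w$ is holomorphic, (2.3) gives a biholomorphism
$$
V\times N^*\cong C\setminus A. \tag{3.2}
$$
Hence $N^*$ is a normal space of dimension $m$. It is connected, because $A\subset\Sigma$ and $C^\circ$ is connected and dense.

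For $y\notin A$, the same reasoning applies to all of $T_yC$, and shows that $w_y:A_y\to V_y$ is biholomorphic. By (2.4), we conclude that for $j>k$,
$$
S_j\setminus S_{j-1}\text{ is a complex manifold on which }r^2\text{ is smooth and strictly plurisubharmonic.} \tag{3.3}
$$

**Lemma 3.1.** *There is a holomorphic action $(\lambda,y)\mapsto\lambda\cdot y$ of $\mathbb C^*$ on $N^*$ which preserves each $S_j\cap N^*$, and a constant $\theta\ge1$, such that for $|\lambda|\ge1$,*
$$
|\lambda|\,r(y)\le r(\lambda\cdot y)\le|\lambda|^\theta r(y),\qquad y\in N^*, \tag{3.4}
$$
$$
|\lambda|\,|X|\le|\lambda_*X|\le|\lambda|^\theta|X|,\qquad X\in TN^\circ. \tag{3.5}
$$

*Proof.* The flow of $JE$ fixes $o$ and multiplies $w$ by $e^{it}$. Its closure $T$ in the isometry group of $C$ is therefore a compact connected abelian group preserving $N$. It acts faithfully on the Riemannian manifold $C^\circ$, so by the Myers–Steenrod theorem it is a torus, acting smoothly there. It preserves $J$ and commutes with dilations.

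Thus, in the coordinates $z=D$, each element of the Lie algebra of $T$ has the form $\eta=iPz$, with $P$ Hermitian. The field $JE$ corresponds to $P=I$. Generators of circle subgroups are dense, so we can choose $\eta$ with $2\pi$-periodic flow and $P>0$. After multiplying by an integer, we have $I\le P\le\theta I$.

The quotient of $N^*$ by the dilation with factor $2$ is a compact complex space. The automorphism group of such a space is a complex Lie group, acting holomorphically [Ka]. Hence the flow of $\eta$ on this quotient extends to a holomorphic action of $\mathbb C$. This action lifts to $N^*$, and by periodicity it gives an action of $\mathbb C^*$ in which $e^{it}$ acts as the flow of $\eta$.

An analytic set invariant under the circle is invariant under $\mathbb C^*$. This applies to the sets $S_j\cap N^*$, so $N^\circ$ is also invariant. On $N^\circ$ the positive reals act by the flow of $Pz$. This gives (3.5), and also (3.4) on $N^\circ$. By continuity, (3.4) holds on $N^*$. ∎

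By (3.4) the action is proper, with compact quotient. Its stabilizers are complex subgroups of the unit circle, hence finite. By Holmann's theorem on proper holomorphic actions [Ho],
$$
Z=N^*/\mathbb C^*
$$
is a compact complex space, and each orbit has a neighborhood of the form $(\mathbb C^*\times S)/G$, where $G$ is the stabilizer and $S$ is a slice.

By compactness, the orders of the stabilizers have a common multiple $d$. The slices show that the holomorphic functions satisfying
$$
s(\lambda\cdot y)=\lambda^ds(y) \tag{3.6}
$$
on invariant open sets are the sections of a line bundle $L$ on $Z$. Each orbit meets $\{r=1\}$ in a single orbit of the circle. We therefore get a continuous Hermitian metric on $L$ by setting
$$
\|s\|([y])=|s(y)|\quad\text{when } r(y)=1. \tag{3.7}
$$

## 4. Reduction to the projective case

The metric (3.7) need not be smooth, and its curvature can degenerate along $\Sigma$ when some angle exceeds $2\pi$. We therefore test positivity on one subvariety at a time, using two known results.

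The first is Grauert's criterion [Gr]. A line bundle on a reduced compact complex space is ample if, on every irreducible analytic subset of positive dimension, some positive power of it has a section which vanishes somewhere but not identically.

The second is due to Popovici [Pop]. Suppose a line bundle $L$ on a compact complex manifold of dimension $e$ has a singular metric whose curvature current $\Theta$ satisfies $\Theta\ge0$ and $\int\Theta_{ac}^e>0$, where $\Theta_{ac}$ is the absolutely continuous part. Then $\limsup q^{-e}h^0(L^q)>0$. No Kähler hypothesis is required.

**Lemma 4.1.** *The line bundle $L$ is ample.*

*Proof.* We show by induction on $e$ that $L$ is ample on each analytic subset of dimension at most $e$. This is trivial for $e=0$.

Let $Y\subset Z$ be irreducible of dimension $e\ge1$, and let $\hat Y$ be its preimage in $N^*$. Take the least $j$ with $\hat Y\subset S_j$. Invariant analytic subsets of $N^*$ descend to $Z$. So there is a nowhere dense analytic set $Y'\subset Y$, over whose complement $\hat Y\to Y$ is a submersion of manifolds and $\hat Y$ lies in $S_j\setminus S_{j-1}$.

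A local section $\sigma$ of this submersion gives local coordinates $(z,\zeta)\mapsto \exp(\zeta)\cdot\sigma(z)$ on $\hat Y$. By (3.3) and (3.4), the function $r^2$ is smooth, strictly plurisubharmonic, and independent of $\operatorname{Im}\zeta$, with positive derivative in $\operatorname{Re}\zeta$. Hence
$$
\{r<1\}=\{\operatorname{Re}\zeta+\varphi(z)<0\},
$$
with $\varphi$ smooth. The boundary is strictly pseudoconvex, so $\varphi$ is strictly plurisubharmonic. For a local frame $s$ of $L$ we have
$$
-\log\|s\|=d\cdot\varphi-\log|s\circ\sigma|. \tag{4.1}
$$
Thus (3.7) is smooth and positively curved on $Y\setminus Y'$.

Let $\pi:\tilde Y\to Y$ be a resolution of singularities. The local weights of $\pi^*L$ are continuous, and plurisubharmonic off a nowhere dense analytic set, so they are plurisubharmonic. They are smooth and strictly plurisubharmonic on an open set. Popovici's theorem gives
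$$
\limsup_{q\to\infty} q^{-e}h^0(\tilde Y,\pi^*L^q)>0. \tag{4.2}
$$

The coherent sheaf $\mathcal Q=\pi_*\mathcal O_{\tilde Y}/\mathcal O_Y$ has support of dimension less than $e$, on which $L$ is ample by induction. Hence $h^0(\mathcal Q\otimes L^q)=O(q^{e-1})$, and (4.2) yields $h^0(Y,L^q)\ge2$ for some $q$. A nontrivial combination of two independent sections vanishes at any prescribed point. Grauert's criterion now completes the induction. ∎

Since $\dim Z=m-1$, some power of $L$ has $m$ sections with no common zero, and by ampleness they define a finite map to $\mathbb P^{m-1}$. Regarded as functions, they give a proper holomorphic map with finite fibers,
$$
F:N^*\longrightarrow\mathbb C^m\setminus\{0\}, \tag{4.3}
$$
which is homogeneous of positive degree. By (3.4), $F(y)\to0$ if and only if $y\to o$.

The branch locus of $F$, together with $0$, is a nowhere dense analytic cone in $\mathbb C^m$. By the theorem of Grauert and Remmert [GR], a finite unbranched covering of the complement of a nowhere dense analytic subset of a manifold extends uniquely to a finite branched covering by a normal space. So we obtain a normal space $\hat N$, finite over $\mathbb C^m$, which agrees with $N^*$ over $\mathbb C^m\setminus\{0\}$.

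The sets $\{0<|F|<\varepsilon\}$ are homeomorphic to $N^*$, hence connected. Therefore $\hat N$ has exactly one point over $0$, and $\hat N$ is homeomorphic to $N$.

Now (2.3) makes $C$ a normal complex space, extending the structure on $C\setminus A$. The analytic sets $S_j\cap N^*$ have no isolated points, so by the Remmert–Stein theorem the sets $S_j=V\times(S_j\cap N)$ are analytic. In particular $\Sigma$ is analytic, and Riemann's theorem identifies the structure sheaf with (1.2). This proves (3.1).

Finally, the action of $\mathbb C^*$ extends holomorphically to $N$. By averaging over the circle, we can choose homogeneous functions $x_1,\dots,x_\ell$ that generate the maximal ideal at $o$. Their weights $a_1,\dots,a_\ell$ are positive, by (3.4). They embed a neighborhood of $o$, and hence by homogeneity all of $N$, as a closed analytic set
$$
N\subset\mathbb C^\ell,\qquad \lambda\cdot x=(\lambda^{a_1}x_1,\dots,\lambda^{a_\ell}x_\ell). \tag{4.4}
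$$
Its ideal at $0$ is generated by weighted homogeneous germs, and these are polynomials. This proves Theorem 1.1.

## 5. Further regularity results

We turn to Theorem 1.2, again using descending induction on $k$. Thus we may assume that $N^*$ is a complex manifold, and we must show that $N$ is nonsingular at $o$. Once this is done, we can take $\ell=m$ in (4.4), so that $C\cong\mathbb C^n$.

The function $k$ is constant on open cells, so $A$ is a union of cells. If $y$ is interior to a $2k$-cell of $A$, then $T_yC\cong C$, and $T_yC\setminus A_y$ is homotopy equivalent to the link of that cell. Since $M$ is a PL manifold, we get a homotopy equivalence
$$
N^*\simeq S^{2m-1}. \tag{5.1}
$$
A normal curve is nonsingular, and so is a normal surface germ with simply connected link [Mum]. We therefore assume $m\ge3$.

In what follows, $|\alpha|$ is the norm of a form with respect to the flat metric of $N^\circ$. If $\log|\alpha|$ is plurisubharmonic, we write $\nu(\alpha,y)$ for its Lelong number at $y$. Recall that if $|\alpha|\le1$ on the unit ball of coordinates $z$ centered at $y$, and $\nu(\alpha,y)\ge c$, then $|\alpha|\le|z|^c$.

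**Lemma 5.1.** *The function $\log|\cdot|$ extends to a plurisubharmonic function on the total space of the holomorphic cotangent bundle of $N^*$, and likewise on each positive power of the canonical bundle. In particular, holomorphic sections of these bundles have locally bounded norm. If $\alpha$ is a holomorphic $1$-form with $\alpha(y)\ne0$, then*
$$
\nu(\alpha,y)<1, \tag{5.2}
$$
*and $\nu(\alpha,y)$ depends only on the covector $\alpha(y)$.*

*Proof.* Over $N^\circ$ the function is plurisubharmonic because the metric is flat. Near $S_{n-1}\setminus S_{n-2}$ the metric has the form (1.3) with $\beta<1$, so the function is locally bounded above and extends. Plurisubharmonic functions always extend across analytic sets of codimension at least two in a manifold. This takes care of $S_{n-2}$.

Suppose (5.2) fails, so that $|\alpha|\le C|z|$. Take a small holomorphic disc, with coordinate $\zeta$ centered at $y$, which lies in $N^\circ$ for $\zeta\neq0$ and on which $\alpha(\partial_\zeta)\ne0$. Then $|\partial_\zeta|\ge C^{-1}|\zeta|^{-1}$, so the disc has infinite area near $\zeta=0$. But its area form is a constant multiple of $i\partial\bar\partial r^2$, and $r^2$ is a bounded subharmonic function on the disc. This is a contradiction.

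Finally, a holomorphic form vanishing at $y$ has norm $O(|z|)$. By (5.2), adding it to $\alpha$ does not change the Lelong number. ∎

We continue to write $|\alpha|$ for the extension. Upper bounds proved on $N^\circ$ pass to it by upper semicontinuous regularization.

**Lemma 5.2.** *There are positive integers $q$ and $q'$ such that $(\Lambda^mTN^*)^{\otimes q}$ has algebraic sections, homogeneous of weight $-q'$, with no common zero.*

*Proof.* The bundle $(\Lambda^mTN^*)^{\otimes d}$ descends to a line bundle $K'$ on the projective variety $Z$. By (5.1) and the rational Gysin sequence, $c_1(L)$ spans $H^2(Z,\mathbb Q)$. So $K'$ is numerically equivalent to $\kappa_0L$ for some $\kappa_0\in\mathbb Q$. If $\kappa_0>0$, then $K'-(\kappa_0/2)L$ is ample, and the lemma follows.

Otherwise $L-K'$ is ample. So for some $q$ there is a nonzero $q$-canonical form $\Omega$ on $N^*$ of weight $q$. By (3.5),
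$$
|\Omega|(\lambda\cdot y)\le|\lambda|^{q(1-m)}|\Omega|(y),\qquad|\lambda|\ge1.
$$
Thus $\log|\Omega|$ tends to $-\infty$ at infinity. Choose a closed algebraic curve in $N$ that misses $o$ and passes through a point where $|\Omega|>0$. On this curve $\log|\Omega|$ violates the maximum principle. ∎

Given a smooth projective curve $B$ and a line bundle $\mathcal M$ on it, let $N^*_{\mathcal M}\to B$ be the associated bundle with fiber $N^*$. A section $\sigma$ of this bundle is a tuple of elements $\sigma_i\in H^0(B,\mathcal M^{a_i})$ which satisfy the equations of $N$ and have no common zero. Let $\mathcal T_\sigma$ be the pull-back by $\sigma$ of the vertical tangent bundle. Lemma 5.2 provides a nonzero section of $(\det\mathcal T_\sigma)^q\otimes\mathcal M^{-q'}$, so
$$
\deg\mathcal T_\sigma\ge\kappa\deg\mathcal M,\qquad\kappa=q'/q>0. \tag{5.3}
$$

On rational curves we have a stronger result. The curve may lie entirely in $\Sigma$, where the norm degenerates, and it is (5.2) that handles this case.

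**Lemma 5.3.** *If $B=\mathbb P^1$ and $\mathcal M=\mathcal O(a)$ with $a\ge1$, then $\mathcal T_\sigma$ is a sum of line bundles of positive degree.*

*Proof.* Over $\mathbb C$, the section is a polynomial map $\gamma:\mathbb C\to N^*$ such that $y_t=t^{-a}\cdot\gamma(t)$ has a limit $y_\infty\in N^*$. Write $\mathcal T_\sigma=\bigoplus\mathcal O(\mu_i)$, with $\mu=\mu_1$ the least degree, and suppose $\mu\le0$.

Let $e_1,\dots,e_m$ be the corresponding algebraic coframe along $\gamma$. Then the covectors $t^{-\mu_i}(t^a)^*e_i(t)$ at $y_t$ converge to a coframe at $y_\infty$. The forms $dx_j$ generate the cotangent bundle, so $e_i=\sum_jP_{ij}(t)\,dx_j$, with polynomials $P_{ij}$. Set
$$
G_i(t,x)=\sum_jP_{ij}(t)\bigl(x_j-\gamma_j(t)\bigr),\qquad \alpha_t=d_xG_1(t,\cdot),
$$
for $x\in N^*$, and let
$$
c=\inf_{t\in\mathbb C}\nu(\alpha_t,\gamma(t)). \tag{5.4}
$$
By (5.2), $0\le c<1$. The map $G(t,\cdot)$ is a coordinate system centered at $\gamma(t)$. We denote its inverse by $\Gamma(t,\cdot)$.

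To control $\Gamma$ for large $t$, fix a coordinate ball about $y_\infty$, and on it put
$$
H_i(t,y)=t^{-\mu_i}G_i(t,t^a\cdot y).
$$
These functions are $O(|t|^{K_0})$ for some $K_0>0$. They vanish at $y_t$, and their differentials there converge to a coframe. Hence $H(t,\cdot)$ has a uniformly Lipschitz inverse on a ball of radius $C^{-1}|t|^{-K_0}$.

Fix $K$ with
$$
(1-c)(K+\mu)>K_0. \tag{5.5}
$$
Then for all large $R$, the map $\Gamma$ is defined and holomorphic on $|t|\le R$, $|v|\le R^{-K}$. For $|t|=R$, we have
$$
\Gamma(t,v)=t^a\cdot y,\qquad |y-y_t|\le CR^{-K-\mu}. \tag{5.6}
$$

Let $\beta_t=d_yH_1=t^{-\mu}(t^a)^*\alpha_t$, and let $\beta_t^0$ be the form with constant coefficients that agrees with $\beta_t$ at $y_t$. The coefficients of $\beta_t^0$ are bounded as $t\to\infty$. By (3.5) and Lemma 5.1, $\nu(\beta_t^0,y_t)\ge c$. So at the points (5.6), using (5.5), we get
$$
|\beta_t|\le C|y-y_t|^c+CR^{K_0}|y-y_t|\le CR^{-c(K+\mu)}.
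$$
Another application of (3.5) gives, for $|t|=R$ and $|v|\le R^{-K}$,
$$
|\alpha_t|(\Gamma(t,v))\le CR^{\mu-a-c(K+\mu)}\le CR^{-a-cK}. \tag{5.7}
$$
The last step uses $(1-c)\mu\le0$.

By Lemma 5.1, the logarithm of the left side is subharmonic in $t$, or identically $-\infty$. So (5.7) holds for all $|t|\le R$. Fixing $t$ and letting $R\to\infty$, we obtain $\nu(\alpha_t,\gamma(t))\ge c+a/K$ for every $t$. This contradicts (5.4). ∎

Theorem 1.2 is now a consequence of the following statement, in which the metric no longer appears.

**Proposition 5.4.** *Let $N$ be a normal weighted homogeneous variety as in (4.4), of dimension $m\ge3$. Suppose that $N^*$ is nonsingular and simply connected, and that the conclusions of Lemmas 5.2 and 5.3 hold. Then $N$ is nonsingular.*

## 6. Polynomial curves

To prove Proposition 5.4, we identify $N$ with a space of polynomial curves. Translating the parameter of the curves will then move the vertex.

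The variety $N$ and the sections in Lemma 5.2 are defined over a finitely generated subring $\Lambda\subset\mathbb C$. After localizing $\Lambda$, we may assume that the $a_i$ are units, and that in each geometric fiber $N^*$ is smooth of pure dimension $m$ and the sections have no common zero. Let $\mathbb F$ denote either $\mathbb C$ or the algebraic closure of a finite residue field of $\Lambda$. Then (5.3) holds over $\mathbb F$.

By an *admissible curve* we mean a nonconstant polynomial map $\gamma:\mathbb A^1\to N^*$. Its degree is
$$
\deg\gamma=\max_i\,(\deg\gamma_i)/a_i. \tag{6.1}
$$
These numbers form a discrete set. Our first lemma extracts an admissible curve from a family of curves that runs into the vertex. Let $\overline{\mathbb K}$ be the algebraic closure of $\mathbb F((s))$, with its absolute value.

**Lemma 6.1.** *Let $\phi\in\mathbb F[[s,t]]^\ell$ satisfy the equations of $N$. Assume that $\phi(0,0)=0$, that $\phi(0,t)\not\equiv0$, and that $\phi(s,\tau)\ne0$ for all $\tau\in\overline{\mathbb K}$ with $|\tau|<1$. Then there is an admissible curve of degree at most*
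$$
\delta=\min_i\,(\operatorname{ord}_t\phi_i(0,t))/a_i.
$$

*Proof.* For $|\tau|<1$, write $\phi_i(s,\tau+t)=\sum_jc_{ij}t^j$, and set
$$
u_\tau(x)=\max_{i,j}\frac{\log|c_{ij}|+jx}{a_i},\qquad x<0. \tag{6.2}
$$
This function is convex and piecewise linear. It equals $\delta x$ near $0$, and it is constant near $-\infty$ because some $c_{i0}\ne0$. Let $x_\tau$ be its first break point.

By Weierstrass preparation, the nonzero components $\phi_i$ have finitely many zeros in $|\tau|<1$, and there is at least one such zero. Among these zeros choose $\tau$ with $x_\tau$ least. Take $\rho,\varepsilon\in\overline{\mathbb K}$ with $\log|\rho|=x_\tau$ and $\log|\varepsilon|=u_\tau(x_\tau)$. The series
$$
\varepsilon^{-a_i}\phi_i(s,\tau+\rho t) \tag{6.3}
$$
have integral coefficients tending to zero. Their reductions $\gamma_i\in\mathbb F[t]$ satisfy the equations of $N$. The degree of $\gamma$ is the slope of $u_\tau$ just to the right of $x_\tau$, so it lies in $(0,\delta]$.

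Suppose $\gamma(t_1)=o$, and choose $i$ with $\gamma_i\not\equiv0$. By Weierstrass preparation, (6.3) has a zero $\tilde t_1$ that reduces to $t_1$. Recenter at $\tau'=\tau+\rho\tilde t_1$, which is a zero of $\phi_i$. The reduction becomes $\gamma(t_1+t)$, which is nonzero but has no constant term. Hence $u_{\tau'}(x_\tau)>u_{\tau'}(-\infty)$, so $x_{\tau'}<x_\tau$. This contradicts the choice of $\tau$. ∎

Suppose that an admissible curve exists over $\mathbb F$. Choose one of least degree, and write this degree as $a/b$ in lowest terms. Let $c_i$ be the coefficient of $t^{aa_i/b}$ in its $i$th component, with $c_i=0$ if the exponent is not an integer.

Let $\mathcal H$ be the affine scheme of polynomial maps $\mathbb A^1\to N$ of degree $a/b$ with these leading coefficients. The admissible curves form an open subset $\mathcal H^\circ$. Let $H$ be the closure of an irreducible component of $\mathcal H^\circ$, with its reduced structure. It is invariant under translations of $t$. Write
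$$
\gamma^0(t)=(c_it^{aa_i/b})_i,\qquad \operatorname{ev}(\gamma)=\gamma(0).
$$

**Lemma 6.2.** *The map $\operatorname{ev}:H\to N$ is finite, and $H\setminus\mathcal H^\circ$ consists of the translates of $\gamma^0$. Moreover $a/b\le m/\kappa$.*

*Proof.* Let $\gamma\in H$ with $\gamma(0)=o$. Choose a formal arc in $H$ centered at $\gamma$, with generic point in $\mathcal H^\circ$. Lemma 6.1 and the minimality of $a/b$ give $\operatorname{ord}\gamma_i\ge aa_i/b$ for all $i$. Hence $\gamma=\gamma^0$. Translating, we obtain the description of $H\setminus\mathcal H^\circ$.

The multiplicative group acts on $H$ by $\gamma(t)\mapsto\lambda^a\cdot\gamma(\lambda^{-b}t)$. All the nonleading coefficients have positive weight, so $H$ is a weighted cone with vertex $\gamma^0$. The map $\operatorname{ev}$ is homogeneous, and its fiber over $o$ is just the vertex. It is therefore finite. In particular $\dim H\le m$.

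For a lower bound on $\dim H$, regard $\gamma(t^b)$, for $\gamma\in\mathcal H^\circ$, as a section $\sigma$ of $N^*_{\mathcal O(a)}$ over $\mathbb P^1$, with value $(c_i)$ at infinity. The group $G$ of $b$th roots of unity acts on this bundle, by $(t,x)\mapsto(\zeta t,x)$ in the affine chart. Then $\mathcal H^\circ$ is the space of invariant sections with this value at infinity.

Since $b$ divides some $a_i$, it is invertible in $\mathbb F$, so taking $G$-invariants is exact. The deformation theory of sections ([Ko], II.1) shows that the tangent space and an obstruction space for $\mathcal H^\circ$ are
$$
H^0(\mathcal T_\sigma(-\infty))^G\quad\text{and}\quad H^1(\mathcal T_\sigma(-\infty))^G. \tag{6.4}
$$

These are the cohomology groups of the rank $m$ bundle $\mathcal E=(\pi_*\mathcal T_\sigma(-\infty))^G$, where $\pi(t)=t^b$. The subsheaf $\pi^*\mathcal E$ of $\mathcal T_\sigma(-\infty)$ agrees with $\mathcal T_\sigma$ on $\mathbb A^1$, and contains $\mathcal T_\sigma(-b\infty)$. So $b\deg\mathcal E\ge\deg\mathcal T_\sigma-mb$. By (5.3),
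$$
\dim H\ge\chi(\mathcal E)=\deg\mathcal E+m\ge\kappa a/b.
$$
Together with $\dim H\le m$, this proves the last assertion. ∎

**Lemma 6.3.** *There is an admissible curve over $\mathbb C$.*

*Proof.* First let $\mathbb F$ have positive characteristic. The preimage of $N$ under $(x_i)\mapsto(x_i^{a_i})$ is an ordinary cone of dimension $m$. Normalizing a curve in its projectivization, we obtain a smooth projective curve $B$ of some genus $g$, a line bundle $\mathcal M$ of positive degree, and a section $\sigma$ of $N^*_{\mathcal M}$. Pulling back by a power of Frobenius leaves $g$ unchanged, so we can arrange that $\kappa\deg\mathcal M>mg$.

Fix $z\in B$. The space of sections with value $\sigma(z)$ at $z$ has dimension at least $\deg\mathcal T_\sigma-mg$, which is positive by (5.3). So there is a nonconstant family $\sigma_s$ of such sections, parametrized by a smooth curve.

This family takes values in the affine space $\bigoplus H^0(B,\mathcal M^{a_i})$. It therefore has a pole at some point $s=0$ of the completed parameter curve. After a ramified base change, there is an integer $e>0$ such that $s^e\cdot\sigma_s$ has a nonzero limit at $s=0$. This limit vanishes at $z$, because $\sigma_s(z)$ is constant. Expanding $s^e\cdot\sigma_s$ in $s$ and a local parameter at $z$, we can apply Lemma 6.1.

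Thus an admissible curve exists over $\mathbb F$, and by Lemma 6.2 there is one of degree at most $m/\kappa$. By Chevalley's theorem, the existence of an admissible curve with this degree bound is a constructible condition on $\operatorname{Spec}\Lambda$. It holds at all closed points, hence at the generic point, and hence over $\mathbb C$. ∎

We now take $\mathbb F=\mathbb C$ and construct $H$ as above. For $\gamma\in\mathcal H^\circ$, Lemma 5.3 shows that $H^1(\mathcal T_\sigma(-\infty))=0$, and that $H^0(\mathcal T_\sigma(-\infty))$ maps onto the fiber at $t=0$. Since $G$ acts trivially on this fiber, the invariant sections map onto it as well. By (6.4), $\mathcal H^\circ$ is smooth and $\operatorname{ev}$ is a submersion on it. By Lemma 6.2, $\operatorname{ev}$ is then étale on $H\cap\mathcal H^\circ$.

Let $\tilde H$ be the normalization of $H$. The finite surjective map $\tilde H\to N$ is étale outside a set of dimension one. As $m\ge3$, purity of the branch locus shows that it is étale over all of $N^*$. Since $N^*$ is simply connected and $\tilde H$ is irreducible, the map has degree one. Since $N$ is normal,
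$$
\tilde H\cong N.
$$

Translation of $t$ defines an action of $\mathbb C$ on $H$, which has no fixed point because the curves are nonconstant. This action lifts to $\tilde H$. Hence some automorphism of $N$ carries $o$ into $N^*$, and $N$ is nonsingular at $o$. Proposition 5.4 and Theorem 1.2 follow.
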